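\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb,amsmath,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\les{\lesssim}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\tV}{\widetilde{V}}
\newcommand{\sg}{\mathsf{g}}
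\numberwithin{equation}{section}

\title[The critical random field model above six dimensions]{Scaling limit of the critical random field $|\varphi|^4$ model above six dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the nearest neighbor $N$-component $|\varphi|^4$ model in a quenched i.i.d.\ random field, with bounded spins and weak coupling. For every $d\geq 7$ and $N\geq 1$, we construct a critical point and find the scaling limit on a torus of side $L$. The field converges to the bi-Laplacian Gaussian field. Its thermal fluctuations are smaller by a factor $1/L$ and converge to the Gaussian free field with the same stiffness. The magnetization is $L^{-d/6}$ times the cube root of a Gaussian vector. This confirms the Gaussian critical behavior above six dimensions predicted by Imry and Ma.
\end{abstract}
\maketitle

\section{Main result}

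Ferromagnets in a quenched random field have been studied since the work of Imry and Ma \cite{IM}, who predicted that the field raises the upper critical dimension from four to six. Much is now proved about the presence or absence of long range order \cite{Imb,BK,AW,DZ,DHP}. The behavior at the critical point in high dimensions has remained a matter of perturbation theory and simulation.

We work in the following setting. Let $N\geq1$, let $L$ be a power of two, and let $\{h_x\}$ be i.i.d.\ vectors in $\R^N$ indexed by $(\Z/L\Z)^d$. Their law is $O(N)$-invariant, has moments of all orders, and is not concentrated at $0$. For $g>0$ and $\nu\in\R$, set
\[
H(\varphi)=\sum_{\{x,y\}}|\varphi_x-\varphi_y|^2+\sum_x\big(g|\varphi_x|^4+\nu|\varphi_x|^2-h_x\cdot\varphi_x\big),
\]
where the first sum is over nearest neighbor edges. The Gibbs measure is
\begin{equation}\label{eq:gibbs}
\mu_h(d\varphi)\propto e^{-H(\varphi)}\prod_x 1_{|\varphi_x|\leq 1/g}\,d\varphi_x,\qquad \varphi_x\in\R^N.
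\end{equation}
When $g=0$, the field is a multiple of $(\nu-\Delta)^{-1}h$ plus an independent Gaussian field. The prediction of \cite{IM,AIM,PS} is that for $d>6$ the critical model looks like this one at $\nu=0$, with renormalized constants. Our goal is to prove it.

\subsection{The critical field}

For $p\in\Z^d$ let $\hat\varphi(p)=L^{-d}\sum_x\varphi_xe^{-2\pi ip\cdot x/L}$. Let $\xi(p)$ be the Fourier coefficients of a standard $\R^N$-valued white noise on the unit torus.

\begin{thm}\label{t:main}
Let $d\geq7$ and $N\geq 1$. There is $g_0>0$, depending on $d$, $N$ and the law of $h_0$, such that for every $g\in(0,g_0]$ there are $\nu_c\in\R$ and $a_*,b_*,\sigma_*>0$ with the following property. If $\nu=\nu_c$, then under $\P(dh)\mu_h(d\varphi)$, as $L\to\infty$,
\[
L^{d/6}\hat\varphi(0)\Rightarrow M_*,\qquad
L^{d/2-2}\hat\varphi(p)\Rightarrow\frac{\sigma_*\xi(p)}{4\pi^2a_*|p|^2}\quad(p\neq0),
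\]
jointly for any finite set of modes. Here $M_*$ solves $b_*|M_*|^2M_*=\sigma_*\xi(0)$.
\end{thm}

\begin{rem}
The nonzero modes converge to those of the bi-Laplacian Gaussian field. In this sense the disconnected exponent $\bar\eta$ vanishes. The zero mode is not Gaussian, and its size agrees with the modified finite-size scaling observed for $d=7$ in \cite{Fyt}.
\end{rem}

\begin{rem}
The bound on the spins in \eqref{eq:gibbs} acts only where the weight $e^{-g|\varphi|^4}$ is of order $e^{-1/g^3}$. We use it to keep all local Boltzmann factors bounded, and we do not treat unbounded spins.
\end{rem}

Without disorder, Gaussian critical behavior in $d\geq4$ is known from correlation inequalities \cite{Aiz,Fro,AD} and, at weak coupling, from the renormalization group \cite{GK,BBS}; see \cite{DMPS} for a recent approach in $d>4$. With a random field, the argument of Parisi and Sourlas \cite{PS} replaces the model by a stochastic elliptic equation. This equation has been analyzed rigorously for convex potentials \cite{KLP,ADG}, but the potential is not convex at the critical point. The validity of the perturbative picture has been debated for a long time \cite{BD,Ryc}, and its numerical support in $d=7$ comes from \cite{AH,Fyt}. We know of no earlier construction of a critical scaling limit for a short range random field ferromagnet in $d\geq3$.

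\subsection{Thermal fluctuations}

The fluctuations in Theorem~\ref{t:main} come entirely from the disorder. To see the thermal ones, we take two independent samples $\varphi^1,\varphi^2$ of the same measure $\mu_h$.

\begin{thm}\label{t:thermal}
In the setting of Theorem~\ref{t:main}, for any finite set of modes $p\neq0$, the joint law under $\mu_h\otimes\mu_h$ of
\[
2^{-1/2}L^{d/2-1}\big(\hat\varphi^1(p)-\hat\varphi^2(p)\big)
\]
converges weakly, in $\P$-probability, to that of $\xi(p)/(2\pi\sqrt{a_*}\,|p|)$.
\end{thm}

\begin{rem}
The limit is the Gaussian free field with the same $a_*$, so the connected exponent $\eta$ also vanishes. The ratio of thermal to disorder variance is of order $L^{-2}$. This is the loss of two dimensions found in \cite{AIM,PS}.
\end{rem}

Our proof is a block spin renormalization with background fields, in the tradition of \cite{GK,Bal}. It uses no correlation inequalities. The fixed point is at zero temperature, and rare regions of the disorder destroy convexity on every scale. At each step we replace the effective Hamiltonian by a minorant that agrees with it on small fields and makes the fluctuation integral uniformly convex for all fields. The difference is carried as a product of local factors. After a fixed number of steps, these factors and the old rare regions are absorbed into the Hamiltonian.

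The multiscale treatment of rare regions goes back to Bricmont and Kupiainen \cite{BK}. We also use polymer extraction as in \cite{BY}, checkerboard conditioning as in \cite{OP}, and the nested interval argument of \cite{BS}.

Section~\ref{s:eff} sets up the induction. Sections~\ref{s:step} and~\ref{s:rare} prove its two steps, and Section~\ref{s:limit} proves the theorems. Section~\ref{s:disc} contains some comments. Two auxiliary tools are proved in the appendices.

\subsection{Notations}

\begin{itemize}
\item Distances between sites are in the sup norm. For $y\in\mathbb C^N$, $|y|$ is the Hermitian norm, $y^2=y\cdot y$ and $y^4=(y^2)^2$. For a field, $\|Y\|=\max_x|Y_x|$ and $\|Y\|_2$ is the $\ell^2$ norm. A vector $y$ also denotes the constant field $y$.
\item Exponents $C$, as in $K^C$, depend only on $d$ and $N$. We choose a small $\gamma$, then large integers $n,n_1,n_2,r$, and $g_0$ last. Constants in $\les$ and $O(\cdot)$, and constants $c>0$, do not depend on $g$, $L$ or the level.
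\item At a fixed level $k$ we drop the index, and a prime refers to level $k+1$.
\item In a partition into cubes, two cubes \emph{touch} if their closures meet. A \emph{clique} is a nonempty set of pairwise touching cubes.
\item A family $(F_S)$ indexed by sets of cubes is \emph{multiplicative} if $F_\emptyset=1$ and $F_{S\cup S'}=F_SF_{S'}$ whenever no cube of $S$ touches a cube of $S'$. We write
\[
F^\sharp(X)=\sum_{S\subset X}(-1)^{|X\setminus S|}F_S,\qquad\text{so that}\qquad F_S=\sum_{X\subset S}F^\sharp(X).
\]
\end{itemize}

\section{Effective Hamiltonians}\label{s:eff}

We define the block spins, state the result of one step, and then formulate the induction.

\subsection{Block spins}

Let $\la_0=g^{1/9}$ and $\ell_0=1$. Define recursively $K_k,W_k,P_k$ as the largest powers of two not exceeding $\la_k^{-\gamma},\la_k^{-\gamma^3},\la_k^{-\gamma^5}$, and
\begin{gather*}
\ell_{k+1}=K_k\ell_k,\qquad s_k=\la_0^4\ell_k^{21/20},\qquad \theta_k=K_k^{21/20},\qquad R_k=2^ks_k/g,\\
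\la_k=g\ell_k^2s_k^{-2}=\la_0\ell_k^{-1/10},\qquad \beta_k=\ell_k^{d-2}s_k^{-2},\qquad \eps_k=\ell_k^{2-d/2}s_k .
\end{gather*}
The block spin $Y^k$ will be $s_k$ times an average of $\varphi$ on scale $\ell_k$. Its density should resemble $\exp(-\beta\sum[|\nabla Y|^2+\la Y^4-\eps\eta\cdot Y])$ with a noise $\eta$ of order one. We have
\begin{equation}\label{eq:scal}
\la'=K^2\theta^{-2}\la,\qquad\beta'=K^{d-2}\theta^{-2}\beta,\qquad\eps'=K^{2-d/2}\theta\eps,
\end{equation}
and, since $d\geq7$,
\begin{equation}\label{eq:eps}
\eps\leq\la^4,\qquad \eps^{-2}\leq\beta\leq\la^{-C},\qquad R\leq\la^{-11}.
\end{equation}
For small $\gamma$ and $g$ we also have, for every exponent $C$ met below,
\begin{equation}\label{eq:order}
WP^{10}\leq W'\leq W^2,\qquad K'\geq KW^C,\qquad W^C\leq K^{1/100},\qquad K^C\leq\la^{-1/100}.
\end{equation}
Let $\kappa_k=c_0^{k+1}$, where the small constant $c_0$ is fixed in Section~\ref{s:new}. Then $1/\kappa\leq P$. We call a quantity \emph{negligible} if it is $O(e^{-cP^2})$. Multiplication by $e^P$ or by a power of $1/\la$ preserves this property.

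Level $k$ lives on the torus of side $L/\ell_k$, and $|Y_x^k|\leq R_k$. A site $B$ of level $k+1$ is identified with the block $KB+\{0,\dots,K-1\}^d$. Let $\rho$ be the uniform law on $\{0,\dots,K-1\}^d$, and
\[
(QY)_B=\sum_x\rho^{*n}(x-KB)Y_x.
\]
Put $Y^0=s_0\varphi$. Given $Y^k=Y$, the variables $Y^{k+1}_B$ are independent with densities $\mathcal T(\cdot\,|\theta(QY)_B)$, where for $|z|\leq R'/2$
\[
\mathcal T(y|z)=(\beta'/\pi)^{N/2}e^{-\beta'(y-z)^2}\big[t_0(z)+t_1(z)\cdot(y-z)\big]1_{|y|\leq R'} .
\]
The coefficients $t_0,t_1$ are determined by requiring mass one and mean $z$. The logarithm of the bracket is negligible.

\subsection{Admissible Hamiltonians}

Let $\Box_x$ be the cube of radius $W$ around $x$, and let $\|Y\|_x$ be the maximum of $|Y|$ on it. With $\omega(y)=y^4/(2+y^4)$, define
\[
\cE^\circ_x(Y)=\sum_{|y-x|\leq1}\big[(Y_y-Y_x)^2+\la\omega(Y_y)\big].
\]
Let $\cE_x$ be the average of $\cE_y^\circ$ over $|y-x|<W$. We write $\cE_x=\cD_x+\la\Omega_x$, where $\cD_x$ is the gradient part.

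From now on the \emph{disorder} consists of $h$ and some independent auxiliary variables, introduced in Section~\ref{s:new}. All our constructions follow local rules that do not depend on $L$. They commute with $O(N)$ and, at level $k$, with translations by $W\Z^d$.

A Hamiltonian $U=\sum_xu_x$ built in this way is \emph{admissible} if $u_x$ depends only on $Y$ and the disorder in $\Box_x$, if $|u_x|\leq\la^{-30}$, and if the following two conditions hold.

\medskip
\textbf{(H1)} For $\|Y\|_x<1$,
\[
u_x(Y)=q_x(Y)+mY_x^2+V_x(Y)+\tV_x(Y).
\]
The first three terms are deterministic, $O(N)$-invariant and covariant under all translations. Moreover:
\begin{itemize}
\item $q_x$ is a quadratic form that is unchanged when a constant is added to $Y$, and $\sum_xq_x(Y)=(Y,AY)$ with $A\leq5d$;
\item $V_x$ and $\tV_x$ are holomorphic on the complex domain $\|Y\|_x<1$, where $|V_x|\leq K\la$ and $|\tV_x|\leq K\eps$;
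\item $\tV_x(0)=0$, and $V_x$ vanishes to fourth order at $0$;
\item on constants, $V_x(y)=\sg\la y^4+O(|y|^6)$ with $|\sg-1|\leq\la_0^{1/2}-\la^{1/2}$.
\end{itemize}

\textbf{(H2)} For all $Y$, $u_x(Y)\geq\kappa\cE_x(Y)-\la^{5/4}$.

\medskip
The symbol of $A$ is $A(p)=p\cdot\Sigma p+O(W^C|p|^4)$, which defines a matrix $\Sigma$. Define $\eta_x\in\R^N$ by $\tV_x(y)=-\eps\eta_x\cdot y+O(|y|^2)$. By symmetry, $\eta_x$ is centered. Let $\sigma^2$ be the limiting variance per site of the sum of one component of $\eta$ over a large cube.

Since the rules are local, they can be applied on an \emph{auxiliary torus}: we keep the data in a cube whose side is a power of two and impose periodic boundary conditions. We call a real or complex field \emph{flat} if $\|Y\|\leq1/K$ and $\|\nabla Y\|\leq K^{-2-1/30}$.

\begin{prop}\label{p:step}
Let $U$ be admissible at level $k$, with $|m|\leq\la^{3/2}$, and put $D=KWP^3$. There are an admissible $U'$, a probability density $\pi(\cdot|Y')$ and positive factors $f_\alpha(Y,Y')$ such that
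\begin{equation}\label{eq:step}
e^{-\beta U(Y)}\prod_B\mathcal T(Y'_B|\theta(QY)_B)=\mathrm{const}\cdot e^{-\beta'U'(Y')}\,\pi(Y|Y')\prod_\alpha f_\alpha(Y,Y').
\end{equation}
They have the following properties.
\begin{enumerate}
\item[(i)] Under $\pi$, $Y_x$ is a function of $Y'$ and of i.i.d.\ variables, all within distance $O(D)$ of $x$.
\item[(ii)] Each site carries $O(1)$ factors. They have range $O(D)$, satisfy $|\log f_\alpha|\leq\la^{-C}$, and are of three kinds.
\begin{itemize}
\item The \emph{penalty} at $x$ depends only on $Y$ and is at most $1$. It equals $1$ if $Y$ is flat on $\Box_x$, and is at most $e^{-1/\la}$ if $\|Y\|_x\geq1$.
\item \emph{Small} factors satisfy $|\log f_\alpha|\leq e^{-P}$.
\item An \emph{exceptional} factor is present only on a local event for the disorder, of probability at most $e^{-W}$.
\end{itemize}
\item[(iii)] On a torus with at most $e^P$ sites there is a random map $\Phi$, holomorphic on $\|Y'\|<2$, with flat values. For real $Y'$, $\Phi(Y')$ is real and its law is within $e^{-P}$ of $\pi(\cdot|Y')$ in total variation.
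\item[(iv)] We have $m'=K^2m+O(K^C(m^2+\eps))$, and $\sg,\Sigma,\sigma$ change by $O(K^C\la)$.
\end{enumerate}
The bound on $\tV'$ and the additive error in (H2) hold for $U'$ with a factor $\frac12$ to spare.
\end{prop}

\subsection{The induction}

At level $k$, a \emph{cell} is a cube of the partition into cubes of side $W/16$. We write $x_b$ for the corner of the cell $b$, and set
\[
E_b=\la^{-C_0}\Big(1+\max_{x\text{ in }b}|h_x|\Big).
\]
The maximum is over the original sites lying in $b$, and $C_0=C_0(d,N)$ is fixed in Section~\ref{s:extract}. For $k$ a multiple of $n_2$ we make the following statement.

\medskip
\textbf{Statement $\mathscr I_k$}: the density of $Y^k$ is proportional to $e^{-\beta U}F_{\rm all}$. Here $U$ is admissible, and $F_{\rm all}$ is the member indexed by all cells of a positive multiplicative family $(F_S(Y))$ such that:
\begin{enumerate}
\item[(F1)] $F_S$ depends on $Y$ and the disorder within distance $W$ of $S$;
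\item[(F2)] $|\log F_{S\cup\{b\}}-\log F_S|\leq E_b$;
\item[(F3)] $|F^\sharp(X)|\leq\prod_{b\in X}w_b$, where
\[
w_b=\begin{cases}e^{E_b}&\text{if $b$ is bad},\\ \la^r&\text{if $b$ is not bad and }\|Y\|_{x_b}<1,\\ e^K&\text{otherwise.}\end{cases}
\]
The event that $b$ is \emph{bad} depends on the disorder within distance $W$ of $b$, and has probability at most $\la^r$.
\end{enumerate}

\begin{prop}\label{p:stage}
Assume $\mathscr I_k$, and suppose that the masses produced by Proposition~\ref{p:step} satisfy $|m_j|\leq\la_j^{3/2}$ for $k\leq j<k+n_2$. Then $\mathscr I_{k+n_2}$ holds. Its Hamiltonian differs from the one produced by Proposition~\ref{p:step} only in the terms $\tV_x$ of (H1), by $O(K\eps^2)$ at that level, and by terms of the same size outside the domain of (H1).
\end{prop}

We check $\mathscr I_0$ for $|\nu|\leq\la_0^{3/2}$. Let $q_x$ be the sum of $(Y_y-Y_z)^2$ over the edges in $\Box_x$, normalized so that $A=-\Delta$. Let $V_x$ be the average of $\la Y_y^4$ over $\Box_x$, let $m=\nu$, and let $\tV_x=-\eps h_x\cdot Y_x1_{|h_x|\leq K}$. Half of $V_x$ absorbs the last two terms at a cost $W^C\la^2$, so (H2) holds. Let $F_S$ be the product of $e^{h_x\cdot\varphi_x}$ over the sites of $S$ with $|h_x|>K$, and call a cell bad if it contains such a site. Then (F1)--(F3) hold, because $h_0$ has all moments.

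We can now choose the critical point. The only discontinuous operation in the construction is the comparison of a norm with an independent uniform threshold, in Section~\ref{s:new}. For each $\nu$, ties have probability zero. By dominated convergence, $m_k$ is therefore a continuous function of $\nu$ wherever it is defined.

Suppose that $m_k$ maps a closed interval $I_k$ onto $[-\la_k^{3/2},\la_k^{3/2}]$. By (iv) and the intermediate value theorem, $I_k$ contains a closed interval $I_{k+1}$ with the same property at level $k+1$. Choose $\nu_c\in\bigcap_kI_k$. At $\nu_c$ the construction never stops, and
\begin{equation}\label{eq:mass}
|m_k|\leq K_k^C\eps_k .
\end{equation}
Indeed, if this failed for a large enough $C$, then (iv) would make $|m_j|$ increase for all $j\geq k$, whereas $m_j\to0$. Also, $\sg_k,\Sigma_k,\sigma_k$ converge to limits $\sg_*,\Sigma_*,\sigma_*$. For small $g$ these are close to $1$, the identity matrix, and the standard deviation of a component of $h_0$.

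\section{One step: proof of Proposition~\ref{p:step}}\label{s:step}

\subsection{A convex minorant}

On $\{\|Y\|_x<1\}$ put $\cW_x=u_x-q_x$. This function is holomorphic and bounded by $2K\la$, so (H2) gives $q_x\geq\kappa\cD_x-3K\la$ there. Both $q_x$ and $\cD_x$ are quadratic and ignore constants, and $\cD_x\geq W^{-C}$ when $Y_x=0$ and $\|Y\|_x=\frac12$. Hence $q_x\geq\frac\kappa2\cD_x$ everywhere.

Let $\tilde q_x=q_x-\frac\kappa4\cD_x$ and $\delta=K^{-2-1/40}$. Fix a smooth $\psi$ with $0\leq\psi''\leq2$, equal to $s^2$ on $[0,1]$ and affine on $[2,\infty)$. The function $\Psi_x=\delta^2\psi(\sqrt{\tilde q_x}/\delta)$ is convex and lies between $0$ and $\tilde q_x$. Its Hessian is at most that of $\tilde q_x$, and its gradient is $O(\delta)$.

Let $\chi_x=\prod_{y\in\Box_x}\chi(|Y_y|)$, where $\chi$ is a smooth cutoff equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. Define
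\[
\mathcal C_x=\tfrac\kappa4\cD_x+\chi_x\Psi_x,\qquad v_x=\chi_x\cW_x+(1-\chi_x)\tfrac\kappa4\la\Omega_x,\qquad\hat u_x=\mathcal C_x+v_x .
\]
The function $v_x$ and its first two derivatives are $O(K^C\la)$ for all $Y$. We have
\[
u_x-\hat u_x=\chi_x(\tilde q_x-\Psi_x)+(1-\chi_x)\big(u_x-\tfrac\kappa4\cE_x\big).
\]
Where $\chi_x<1$ we have $\cE_x\geq\la W^{-C}$, so the last bracket is at least $\la^2$ by (H2). On flat fields, $\chi_x=1$ and $\tilde q_x\leq\delta^2$. Thus $e^{-\beta(u_x-\hat u_x)}$ has the properties required of the penalty.

The minorant retains a lower bound, with a better additive error:
\begin{equation}\label{eq:low}
\hat u_x\geq\tfrac\kappa8\cE_x-2\la^{3/2}.
\end{equation}
It suffices to prove this bound for $\frac\kappa4\cD_x+\cW_x$ when $\|Y\|_x\leq\frac12$. For a constant field $y$ we have $\cW_x(y)\geq\frac\kappa2\cE_x(y)-\frac32\la^{3/2}$. This follows from (H1) if $|y|\leq1/K$, and from (H2) otherwise. Passing from the constant $Y_x$ to $Y$ changes $\cW_x$ and $\la\Omega_x$ by at most $K^C\la\sqrt{\cD_x}\leq\frac\kappa{16}\cD_x+K^C\la^2$. This proves \eqref{eq:low}.

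For $t\in[0,1]$ let
\[
\cU^t(Y,Y')=\sum_x(\mathcal C_x+tv_x)(Y)+K^{d-2}\|QY-Y'/\theta\|_2^2,\qquad\cU=\cU^1 .
\]
Up to a constant, the penalties and small factors, the left side of \eqref{eq:step} is $e^{-\beta\cU}$. The Poincar\'e inequality on cubes of side $O(K)$ gives
\begin{equation}\label{eq:poin}
\|\zeta\|_2^2\les K^2\big(\|\nabla\zeta\|_2^2+K^{d-2}\|Q\zeta\|_2^2\big).
\end{equation}
The terms with derivatives of $\chi_x$ or $v_x$ contribute $O(W^C\delta+K^C\la)$ to the Hessian, which is much less than $\kappa K^{-2}$. Hence, \emph{for all fields},
\begin{equation}\label{eq:convex}
\kappa K^{-2}\les\nabla_Y^2\cU^t\les1 .
\end{equation}
Let $\phi^t(Y')$ be the minimizer of $\cU^t$ over $\|Y\|\leq R$. Let $\bar\pi(Y|Y')=e^{-\beta\cU}/\mathcal Z(Y')$ be the corresponding Gibbs density at $t=1$. By Lemma~\ref{l:decay}, both depend negligibly on the data at distance $D/10$, and
\begin{equation}\label{eq:phit}
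\|\phi^t-\phi^0\|\leq K^C\la .
\end{equation}

Let $M=A+K^{d-2}Q^*Q$, and let $\cL Y'$ minimize $(Y,AY)+K^{d-2}\|QY-Y'/\theta\|_2^2$. The linear map $\cL$ sends the constant $y$ to $y/\theta$. By Lemma~\ref{l:lin},
\begin{equation}\label{eq:L}
\|\cL Y'\|+K\|\nabla\cL Y'\|\leq W^C\theta^{-1}\|Y'\| .
\end{equation}
For complex $Y'$ with $\|Y'\|<2$, consider the equation
\begin{equation}\label{eq:zeta}
2M\zeta=-t\nabla\sum_x\cW_x(\cL Y'+\zeta).
\end{equation}
Since $M^{-1}$ has norm at most $K^C$ on $\ell^\infty$, the contraction principle gives a holomorphic solution with $\|\zeta\|\leq K^C\la$. Removing the terms $\tV_x$ changes it by $O(K^C\eps)$. The field $\cL Y'+\zeta$ is flat, with room to spare. For real $Y'$ it is therefore a critical point of $\cU^t$, and so it equals $\phi^t$.

\subsection{The kernel $\pi$ and the map $\Phi$}\label{s:pi}

Partition the torus into cubes $b$ of side $D$, color them by the parities of their coordinates, and order the $2^d$ colors. Let $b^+$ be the $D/2$-neighborhood of $b$, and let $\Delta_b$ be $b^+$ minus the cubes of earlier colors.

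Consider the Gibbs measure of $\beta\cU$ on $\Delta_b$, with the given values of $Y$ on $b^+\setminus\Delta_b$ and with $0$ outside $b^+$. Let $\pi_b$ be its marginal density on $b$, and put $\pi=\prod_b\pi_b$. Sampling the colors in order gives (i).

The gradient of $\log\pi_b$ in $Y_b$ is a conditional expectation of $-\beta\nabla\cU$. By Lemma~\ref{l:decay}, it changes negligibly if the values outside $b^+$ are changed. The same holds for $\log\pi_b$ itself, since $\pi_b$ is a probability density on a convex set of diameter at most $\la^{-C}$. Now list the cubes color by color. Under $\bar\pi$, the conditional density of $Y_b$ given the previous cubes is a mixture of such marginals. Consequently
\begin{equation}\label{eq:pipi}
\log\pi-\log\bar\pi\ \text{ is negligible on a torus with at most $e^P$ sites.}
\end{equation}

To prove (iii), let $\mathsf B$ be a standard Brownian motion and solve
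\[
d\zeta=-2M\zeta\,dt-\nabla\sum_x\cW_x(\cL Y'+\zeta)\,dt+\sqrt{2/\beta}\,d\mathsf B,\qquad\zeta_0=0,\quad t\leq K^3 .
\]
The event $\sup_t\|\mathsf B_t\|\leq1/\la$ fails with negligible probability. The semigroup $e^{-tM}$ has norm at most $K^C$ on $\ell^\infty$. On this event, Picard iteration for the Duhamel formula therefore gives a solution holomorphic in $Y'$, with $\|\zeta_t\|\leq K^C\la$. Put $\Phi(Y')=\cL Y'+\zeta_{K^3}$ on the event, and $\Phi(Y')=\cL Y'$ off it.

For real $Y'$, the process $\cL Y'+\zeta_t$ stays flat on the event. So it agrees there with the reflected Langevin diffusion for $\bar\pi$. Synchronous coupling with a stationary copy contracts distances at rate $c\kappa K^{-2}$. A negligible extra drift during the last unit of time then makes the two copies meet. By Girsanov's theorem and \eqref{eq:pipi}, this proves (iii).

\subsection{The free energy}

Let $\alpha_B(x)$ be the average of the indicators of the blocks $B'$ with $|B'-B|\leq n+2$. Define
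\[
\cV_B(Y)=\theta^2K^{2-d}\sum_x\alpha_B(x)v_x(Y).
\]
Let $\cU^0_B$ be $\theta^2K^{2-d}$ times the same average of the terms of $\cU^0$ that belong to the blocks $B'$. By \eqref{eq:scal}, $\beta\cU^t=\beta'\sum_B(\cU_B^0+t\cV_B)$.

Using the minimizers on the auxiliary torus of side $16D$ centered at $B$, set
\[
t_B(Y')=\cU^0_B(\phi^0,Y')+\int_0^1\cV_B(\phi^t)\,dt .
\]
If $B$ is the corner block of a cube $b$ of Section~\ref{s:pi}, we also set, on the same auxiliary torus,
\[
\tau_B(Y')=\log\frac{I(\Delta_b\setminus b)}{I(\Delta_b)},\qquad I(\Delta)=\int e^{-\beta[\cU(Y,Y')-\cU(\phi^1,Y')]}\,dY_\Delta ,
\]
where $Y=\phi^1$ outside $\Delta$. For the other blocks put $\tau_B=0$. The integrand is at most $1$, and it is at least $\frac12$ within distance $\la^C$ of $\phi^1$. Hence $|\tau_B|\leq K^C$.

Suppose that $\|Y'\|<1$ on the auxiliary torus. By \eqref{eq:convex}, restricting $I(\Delta)$ to $\|Y-\phi^1\|\leq K^C\beta^{-1/2}$ changes $\tau_B$ negligibly, and we make this change. With $\zeta=Y-\phi^1$, the exponent is then $-\beta(\zeta,M\zeta)+O(K^C\la)$, also for complex $Y'$. Thus $\tau_B$ extends holomorphically to $\|Y'\|<2$, with the same bound.

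We have $\frac d{dt}\min\cU^t=\sum_xv_x(\phi^t)$ and
\[
-\log\mathcal Z=\beta\cU(\phi^1,Y')+\log\bar\pi(\phi^1|Y').
\]
Moreover, $\tau_B$ is negligibly close to $\log\pi_b$ evaluated at $\phi^1$. Together with Lemma~\ref{l:decay} and \eqref{eq:pipi}, this shows that
\[
\cR(Y,Y')=-\beta\cU(Y,Y')-\log\pi(Y|Y')+\sum_B(\beta't_B+\tau_B)(Y')
\]
is negligible on every torus with at most $e^P$ sites.

On a torus of any size, $\cR$ is a sum of terms of range $O(D)$. Its increment when one variable is set to zero can be computed on an auxiliary torus of side $O(D)$, so this increment is negligible. Set the variables to zero one residue class at a time, modulo a power of two of order $D$ that exceeds the range. This writes $\cR-\cR(0,0)$ as a sum of negligible local terms, one for each variable. Their exponentials are the remaining small factors. We have obtained \eqref{eq:step} with the density $t_B+\tau_B/\beta'$ in place of $u_B'$.

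\subsection{The new Hamiltonian}\label{s:new}

It remains to bring this density into admissible form.

\subsubsection{Lower bound}
Let $X=\theta Y$. Let $\mathsf C$ be the smallest cube containing the supports of the averages $(QY)_{B'}$ with $|B'-B|\leq1$. By \eqref{eq:low} and the inequality $\theta^4\omega(z/\theta)\geq\omega(z)$,
\begin{align*}
\cU_B^0+\cV_B+K^C\la^{3/2}\gtrsim{}&\kappa K^{2-d}\sum_{\mathsf C}|\nabla X|^2+\kappa\la'K^{-d}\sum_{x\in\mathsf C}\omega(X_x)\\
&+\sum_{|B'-B|\leq1}(QX-Y')_{B'}^2 .
\end{align*}
By the Poincar\'e inequality, the right side controls $\kappa$ times the average of $(X_x-Y'_{B'})^2$ over $x\in\mathsf C$. Since $\omega(y)\les\omega(z)+(y-z)^2$, it also controls $\kappa\cE_B^{\circ\prime}(Y')$. The implicit constant fixes $c_0$. Using \eqref{eq:phit}, we get
\[
t_B+\tau_B/\beta'\geq2\kappa'\cE^{\circ\prime}_B-K^C\la^{3/2}.
\]
We add $2\kappa'(\cE_B'-\cE_B^{\circ\prime})$ to the density. This does not change its sum over $B$, and it replaces $\cE_B^{\circ\prime}$ by $\cE_B'$ in the lower bound. All later changes are $O(K^C\la^{3/2})$, so (H2) will hold with the stated room. The density is bounded by $K^CR'^2$.

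\subsubsection{The deterministic part}
Let $\|Y'\|<1$ on the auxiliary torus. By \eqref{eq:zeta},
\begin{equation}\label{eq:dec}
t_B=q_B^++\bar t_B+S_B+O(K^C\la\eps),\qquad S_B=\theta^2K^{2-d}\sum_x\alpha_B(x)\tV_x(\cL Y').
\end{equation}
Here $q_B^+$ is the quadratic form $\cU^0_B(\cL Y',Y')$, and $\bar t_B$ is the integral in $t_B$ computed with $\tV=0$. All terms are holomorphic for $\|Y'\|<2$.

The function $\bar V_B=\bar t_B+\E S_B$ is deterministic and $O(N)$-invariant. It is translation covariant, because $W$ divides $K$. Its quadratic Taylor term has size $O(K^C\la^{3/2})$ and can be written as
\[
\sum_{z,z'}c_{zz'}(Y'_{B+z}-Y'_{B+z'})^2+\sum_zc_zY'^2_{B+z}.
\]
Put $m'=\sum_zc_z$. Evaluating on constants gives $m'=K^2m+O(K^C(m^2+\eps))$. We subtract from the density the expression
\[
\sum_zc_z\big(\min(Y'^2_{B+z},1)-\min(Y'^2_B,1)\big),
\]
whose sum over $B$ is zero.

Let $q'_B$ be the sum of $q^+_B$, the $c_{zz'}$ terms, and the gradient part of $2\kappa'(\cE_B'-\cE_B^{\circ\prime})$. By Lemma~\ref{l:decay}, the kernel of $\sum_Bq_B^+$ and its second moments are negligibly close to those of the operator $A^+$ given by the exact quadratic minimization. Its symbol satisfies
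\[
\frac1{A^+(p)}=1+\sum_{l\in\{0,\dots,K-1\}^d}\frac{|\hat\rho(p_l)|^{2n}}{K^2A(p_l)},\qquad p_l=\frac{p+2\pi l}K .
\]
So $A^+\leq1$, and $A^+(p)\sim p\cdot\Sigma p$ as $p\to0$. Hence $A'\leq2$ and $\Sigma'=\Sigma+O(K^C\la)$.

Let $V'_B$ be $\bar V_B$ minus its quadratic Taylor term, plus the $\omega$ part of $2\kappa'(\cE_B'-\cE_B^{\circ\prime})$. This last part is $O(\la')$ and vanishes on constants. The rest equals
\[
\theta^2K^{2-d}\sum_x\alpha_B(x)V_x(\cL Y')+O(K^C\la^2).
\]
On constants this gives $\sg'=\sg+O(K^C\la)$. For general $Y'$, compare $\cL Y'$ on $\Box_x$ with its value at $x$. Then \eqref{eq:L} gives
\[
|V_x(\cL Y')|\les W^C\big(\la\theta^{-4}+K\la\cdot K^{-1}\theta^{-4}+K\la\theta^{-6}\big).
\]
Therefore $|V'_B|\leq W^C\la'\leq K'\la'$.

\subsubsection{The random part}
Subtract from the density its value at $0$, which is $O(K^C\eps)$. What remains of \eqref{eq:dec} and $\tau_B/\beta'$ is
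\begin{equation}\label{eq:tv}
\tV'_B=S_B-\E S_B+O(K^C\la\eps).
\end{equation}
The sum defining $S_B$ has $O(K^d)$ terms. They split into $O(W^d)$ classes of independent terms. By \eqref{eq:L} and the Schwarz lemma, each term is bounded by $K\eps W^C/\theta$.

Apply Hoeffding's inequality at the points of a $K^{-C}$-net of the domain $\|Y'\|<1$. Such a net has at most $\exp(W^{d+1})$ points. By \eqref{eq:scal} and \eqref{eq:order}, with probability at least $1-e^{-W}$,
\[
\sup_{\|Y'\|<1}|\tV_B'|\leq W^CK\eps'\leq\tfrac14K'\eps'.
\]

Let $\vartheta_B$ be independent and uniform on $[\frac14,\frac12]$. These are the auxiliary variables of the disorder. If the supremum exceeds $\vartheta_BK'\eps'$, we remove from the density the product of $\tV'_B$ with the indicator that $\|Y'\|<1$ on the auxiliary torus. This creates the exceptional factor at $B$, and the new $\tV'_B$ is zero.

Finally, \eqref{eq:tv} on constants gives
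\[
\eta'_B=K^{-d/2}\sum_x\alpha_B(x)\eta_x+\mathsf r_B,
\]
where $\mathsf r_B$ is centered, $O(W')$-dependent, and of size $O(K^C\la)$ in $L^2(\P)$. Since $\sum_B\alpha_B=1$, we get $\sigma'=\sigma+O(K^C\la)$. This proves Proposition~\ref{p:step}.

\section{Rare regions: proof of Proposition~\ref{p:stage}}\label{s:rare}

In this section, symbols without an index refer to level $k$. We write $k_1=k+n_1$ and $k_2=k+n_2$, and we set
\[
E_0=\la^{-C_0-3},\qquad P_*=P_{k_1-1}.
\]
Since $\log(1/\la_j)$ grows geometrically, we can choose $n_1$ so that $P_*\geq E_0^2$. We then choose $n_2$ so that $\la_{k_2}$ is at most a large fixed power of $\la_{k_1}$. Last, we choose $r$ so that $\la^{r/4}$ is at most a large fixed power of $\la_{k_2}$. Any power of $1/\la_{k_2}$ is much less than $e^{cP}$.

\subsection{Several steps}

Let $k<j\leq k_2$. Iterating \eqref{eq:step}, we find that the density of $Y^j$ is proportional to
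\[
e^{-\beta_jU_j(Y^j)}\,\mathbf E\Big[F_{\rm all}(Y^k)\prod_\alpha f_\alpha\Big].
\]
Here $\mathbf E$ refers to the chain $Y^{j-1},\dots,Y^k$ generated from $Y^j$ by the kernels $\pi$, and the product runs over all the steps.

Partition level $j$ into \emph{tiles} of side $W_{j-1}P_{j-1}^4$. A tile is much larger than the range of the chain, and it is a union of cells of level $k$. Let $f_t$ be the product of the factors attached to sites in the tile $t$. For a set $S$ of tiles, define
\[
G_S(Y^j)=\mathbf E\Big[F_S(Y^k)\prod_{t\in S}f_t\Big].
\]
This is a positive multiplicative family. We call a tile \emph{plain} if it contains no bad cell and no exceptional factor.

\begin{lem}\label{l:tiles}
We have $|G^\sharp(X)|\leq\prod_{t\in X}w_t$, where
\begin{equation}\label{eq:wt}
\log(1+2w_t)\les1+\sum_{b\subset t\text{ bad}}E_b+\la_j^{-C}\#\{\text{exceptional factors in }t\}.
\end{equation}
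If $t$ is plain and $\|Y^j\|<1$ on the tiles touching $t$, then $w_t\leq\la^{r/2}$.

Suppose that $S$ contains no exceptional factor, and lies in a cube of side at most $\la_{k_2}^{-C}$. If $\|Y^j\|<1$ on the tiles touching $S$, then
\begin{equation}\label{eq:Glow}
G_S\geq\tfrac14\exp\Big(-\sum_{b\subset S\text{ bad}}E_b\Big).
\end{equation}
\end{lem}

\begin{proof}
Expand $F_S$ as a sum of terms $F^\sharp(X')$ over sets $X'$ of cells. In the transform $G^\sharp(X)$, a tile of $X$ contributes $f_t$ if it meets $X'$, and $f_t-1$ otherwise. Summing over $X'$ gives
\[
|G^\sharp(X)|\leq\mathbf E\prod_{t\in X}\Theta_t,\qquad\Theta_t=|f_t-1|+f_t\Big(\prod_{b\subset t}(1+w_b)-1\Big).
\]
The variables $\Theta_t$ of non-touching tiles are independent. H\"older's inequality over the $2^d$ parity classes lets us take $w_t=(\mathbf E\Theta_t^{2^d})^{2^{-d}}$.

If a cell $b$ is not bad and $\|Y^k\|_{x_b}\geq1$, the penalty at $x_b$ compensates its weight, since $e^{-1/\la}(1+e^K)\leq1$. The other cells that are not bad, together with the small factors, contribute at most a factor $2$. This gives \eqref{eq:wt}, even as a pointwise bound on $\Theta_t$.

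Now suppose that $\|Y^j\|<1$ on the tiles touching $S$. By locality we may set $Y^j=0$ elsewhere and work on an auxiliary torus. Apply (iii) at each level. With probability $1-O(e^{-P})$, all of $Y^{j-1},\dots,Y^k$ are flat near $S$, and then all penalties in $S$ equal $1$.

For a plain tile, $\Theta_t\les\la_j^{-C}\la^r$ on this event and $\Theta_t\les1$ off it. This gives $w_t\leq\la^{r/2}$. On the same event, (F3) shows that $F$ is at least $\frac12$ once the bad cells are removed from $S$. Putting them back with (F2) gives \eqref{eq:Glow}.
\end{proof}

\subsection{Holomorphic approximation}

Take $j=k_2$. A \emph{new cell} is a cell of level $k_2$. By \eqref{eq:order}, its side is at least $P_*$ tiles. Call a new cell \emph{regular} if it contains no exceptional factor, contains at most $1/\la$ bad cells, and satisfies $|h_x|\leq1/\la$ throughout. Call it \emph{open} if, in addition, $\|Y^{k_2}\|<1$ on all new cells touching it.

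Let $Z$ be a clique of open cells. Lemma~\ref{l:tiles} gives
\begin{equation}\label{eq:open}
E(Z):=\sum_{t\subset Z}\log(1+2w_t)\leq E_0,\qquad G_Z\geq e^{-E_0}.
\end{equation}

\begin{lem}\label{l:hol}
For each clique $Z$ of regular cells there is a function $\Gamma_Z$ of $Y^{k_2}$ on the new cells touching $Z$ with the following properties. It is holomorphic and $O(E_0)$ on $\|Y^{k_2}\|<1$. At real points of this domain it is real, and $|\Gamma_Z-\log G_Z|\leq e^{-P_*/2}$.
\end{lem}

\begin{proof}
Let $J_S(Y^{k_1})$ be the family $G_S$ for $j=k_1$, with the factors that involve $Y^{k_1}$ omitted. Lemma~\ref{l:tiles} applies to $J$ as well. Since $Z$ is regular, $J_Z\leq e^{E_0}$ for all real fields.

\emph{Step 1.} We show that, for real $Y$ with $\|Y\|<1$ and complex $\zeta$ with $\|\zeta\|\leq\la_{k_2}$,
\begin{equation}\label{eq:phase}
J_Z(Y+\zeta)=(1+o(1))J_Z(Y)\qquad\text{as }g\to0.
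\end{equation}
The field $Y^{k_1}$ enters $J$ only through the densities $\pi_b$ of the last step, and it enters them only through a linear term in the exponent. So each $\pi_b$ is holomorphic, and the shift by $\zeta$ multiplies it by $1+O(\la_{k_1}^{-C}\la_{k_2})$. Only $\la_{k_1}^{-C}$ of these densities are needed for each tile of level $k_1$.

This has two consequences. First, at $Y+\zeta$ the bound on $J^\sharp$ holds with $2w_t$ in place of $w_t$. Second, by positivity of the integrand, \eqref{eq:phase} holds for any set of at most $\la_{k_1}^{-C}$ tiles in place of $Z$.

Let $\cB$ be the set of tiles of level $k_1$ in $Z$ that contain a bad cell. Let $\cN$ be the set of tiles in $Z$ within $P_*$ tiles of $\cB$. The second consequence applies to $\cN$. By the first, $J_{Z\setminus\cB}$ and $J_{\cN\setminus\cB}$ are $1+o(1)$. By Lemma~\ref{l:poly}(a),
\[
|J_ZJ_{\cN\setminus\cB}-J_{Z\setminus\cB}J_\cN|\leq2^{-P_*}e^{O(E_0)}.
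\]
Since $J_\cN(Y)\geq e^{-E_0}$, we get $J_Z=(1+o(1))J_\cN$ both at $Y$ and at $Y+\zeta$. This proves \eqref{eq:phase}.

\emph{Step 2.} Work on an auxiliary torus of side eight new cells, with $Y^{k_2}=0$ away from the cells touching $Z$. Let $\Phi$ be the composition of independent maps from (iii), leading from level $k_2$ down to level $k_1$. By the Cauchy estimate, the map of step $j$ has Lipschitz constant at most $1/K_j$ on $\|Y'\|<1$. Hence, for complex $Y$ with $\|Y\|<1$,
\[
\|\Phi(Y)-\Phi(0)\|\leq\ell_{k_1}/\ell_{k_2}\leq\la_{k_2}.
\]
By \eqref{eq:phase}, the average of $J_Z(\Phi(Y))$ over $\Phi$ is holomorphic, and equals $1+o(1)$ times its positive value at $0$. Let $\Gamma_Z$ be its logarithm.

For real $Y$, the chain down to level $k_1$ can be coupled with these maps except on an event of probability $O(e^{-P_*})$. When the coupling succeeds, the penalties omitted from $J$ equal $1$. The other omitted factors are small. So $|e^{\Gamma_Z}-G_Z|\leq\la_{k_2}^{-C}e^{E_0-P_*}$, and \eqref{eq:open} finishes the proof.
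\end{proof}

\subsection{Extraction}\label{s:extract}

Put $\Gamma_\emptyset=0$. For a set $S$ of new cells, define
\[
F^{\rm new}_S=G_S\exp\Big(-\sum_{Z\subset S}\Gamma^\sharp(Z)\Big),\qquad U^{\rm new}=U_{k_2}-\beta_{k_2}^{-1}\sum_Z\Gamma^\sharp(Z),
\]
where both sums run over cliques of open cells. The density of $Y^{k_2}$ is proportional to $e^{-\beta_{k_2}U^{\rm new}}F^{\rm new}_{\rm all}$.

Attach each term of the last sum to a corner $x$ of a cell of $Z$, and subtract its value at $0$. The term is $O(E_0\eps_{k_2}^2)$ by \eqref{eq:eps}. When $Z$ is regular, it is open on the whole domain $\|Y\|_x<1$, and the term is holomorphic there. We include it in $\tV_x$. The room left in Proposition~\ref{p:step} shows that $U^{\rm new}$ is admissible.

The family $F^{\rm new}$ is positive and multiplicative, and satisfies (F1). Adding one new cell adds at most $\la_{k_2}^{-C}$ old cells and factors, and $O(1)$ terms $\Gamma^\sharp$. So the logarithm changes by at most
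\[
\la_{k_2}^{-C}\la^{-C_0}(1+\max|h_x|).
\]
The same bound holds for $E(\{B\})$, by \eqref{eq:wt}. We fix $C_0=4C$, with $C$ the exponent in this bound. Since $\la_{k_2}\leq\la^2$, we obtain (F2).

Call a new cell \emph{bad} if some new cell touching it, possibly itself, is not regular. There are three ways to fail regularity.
\begin{itemize}
\item An exceptional factor is present. This has probability at most $\la_{k_2}^{-C}e^{-W}$.
\item Some $|h_x|$ exceeds $1/\la$. By the moment assumption, this has probability smaller than any power of $\la$.
\item More than $1/\la$ old cells are bad. Then $c/\la$ of them are independent, so this has probability at most $(\la_{k_2}^{-C}\la^r)^{c/\la}$.
\end{itemize}
Hence a new cell is bad with probability at most $\la_{k_2}^r$.

It remains to bound $(F^{\rm new})^\sharp$. First replace $\Gamma$ by $\log G$ in the definition of $F^{\rm new}$. By \eqref{eq:open} and Lemma~\ref{l:poly}(b), the resulting family has weights
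\[
w_B=e^{O(E_0)+E(\{B\})}\,2^{-cP_*1\{B\text{ deep}\}},
\]
where $B$ is \emph{deep} if all the cells touching it are open.

Restoring $\Gamma$ multiplies the family by a product of factors $1+O(e^{-P_*/2})$ over cliques. This product is a family with weights $e^{-cP_*}$. Now $(FF')^\sharp(X)$ is the sum of $F^\sharp(X_1)F'^\sharp(X_2)$ over $X_1\cup X_2=X$. So the product of families with weights $w$ and $w'$ has weights $w+w'+ww'$.

We check the three cases of (F3). If $B$ is not bad and $\|Y\|_{x_B}<1$, then $B$ is deep, and its weight is at most $e^{-cP_*}\leq\la_{k_2}^r$. If $B$ is only known not to be bad, then $E(\{B\})\les E_0+W_{k_2}^d$, and its weight is at most $e^{K_{k_2}}$. If $B$ is bad, its weight is at most $e^{E_B}$ by the choice of $C_0$. This proves Proposition~\ref{p:stage}.

\section{The scaling limit: proof of Theorems~\ref{t:main} and~\ref{t:thermal}}\label{s:limit}

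Take $\nu=\nu_c$. Let $k$ be the last level at which $T=L/\ell_k$ is at least $K_k^3$, and drop the index. Then $T\leq K^5$, and $K\geq L^{c\gamma}$ with $c$ absolute. The tori at all earlier levels are large enough for the local constructions above. We normalize Fourier coefficients at level $k$ by $T^{-d}$.

\subsection{From $\varphi$ to the block spin}

Fix $p$, and write $T_j=L/\ell_j$. The mode $\hat Y^{j+1}(p)$ is a noise term plus $\theta_j$ times a linear combination of the modes $\hat Y^j(p+lT_{j+1})$.

The coefficient for $l=0$ is $1+O(|p|/T_{j+1})$. Each of the others is $O((|p|/T)^n)$, because $\hat\rho$ vanishes at the nonzero points of $2\pi\Z^d/K_j$. Since $|Y^j|/s_j\leq2^j/g$, the terms with $l\neq0$ contribute $O(L^{-d})$ to $\hat Y(p)/s$ if $n$ is large.

The noise is exactly centered and is independent between sites, with variance $O(1/\beta_{j+1})$. So it contributes $O(\ell_{j+1}L^{-d/2})$ in $L^2$. Summing over $j$, we find, uniformly in $h$,
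\begin{equation}\label{eq:transfer}
\hat Y(p)/s=\Pi_p\hat\varphi(p)+o(L^{1-d/2})\quad\text{in }L^2,
\end{equation}
where $\Pi_p$ is deterministic and tends to $1$. It therefore suffices to study $Y$.

\subsection{The effective field}

Define $f$ by $\sum_x\tV_x(Y)=-\eps(f,Y)+O(\|Y\|^2)$, and let $\xi_L(p)=T^{d/2}\hat f(p)$. Then
\[
\xi_L(p)=T^{-d/2}\sum_x\big(\eta_x+O(KW^C/T)\big)e^{-2\pi ip\cdot x/T}.
\]
The summands are centered, $O(W)$-dependent and $O(K)$. The law of $\eta$ is $W$-periodic and $O(N)$-invariant. Hence the covariances of the $\xi_L(p)$ differ from those of $\sigma\xi(p)$ by $O(K^2W^C/T)$, which tends to $0$. Since also $K^3W^CT^{-d/2}\to0$, the central limit theorem for locally dependent variables \cite{CS} gives
\begin{equation}\label{eq:clt}
\xi_L(p)\Rightarrow\sigma_*\xi(p)\quad\text{jointly in }p.
\end{equation}

\subsection{Laplace's method}

Let $k'$ be the last multiple of $n_2$ not exceeding $k$. With probability tending to one, there is no bad cell at level $k'$ and no exceptional factor after it. By (F3) or Lemma~\ref{l:tiles}, the density of $Y$ is then proportional to $e^{-\beta U}G$. Here $G\leq e^{K^C}$ everywhere, and $G=1+o(1)$ uniformly on $\|Y\|<1$.

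By (H2), $U\geq\la^{5/4}$ when $\|Y\|\geq\la^{1/20}$. On the other hand, $\beta U\leq K^C$ when $\|Y\|\leq1/\beta$. There are only $K^C$ variables, and $\beta\geq\la^{-8}$. So, up to $o(1)$ in total variation, $Y$ has a density proportional to $e^{-\beta U}$ on $\|Y\|\leq\la^{1/20}$.

Write $Y=y+Y^\perp$ with $y=\hat Y(0)$, and put $|Y|_*=|y|+\|Y^\perp\|$. By (H1) and \eqref{eq:mass},
\[
U=(Y^\perp,AY^\perp)+\sg\la T^dy^4-\eps(f,Y)+\cR,
\]
where $\cR$ is holomorphic and, for $|Y|_*\leq\frac12$,
\begin{equation}\label{eq:rem}
|\cR|\leq K^C\big(\la|y|^6+\la|Y|_*^2\|Y^\perp\|^2+\eps|Y|_*^2\big).
\end{equation}
Here we used that $\sum_xV_x$ has no term linear in $Y^\perp$, by translation invariance. On fields of mean zero, $K^{-C}\leq A\leq5d$.

Define $y_*$ and $E_*$ by
\[
E_*=\sg\la T^dy_*^4=\eps T^{d/2}y_*,
\]
and substitute $y=y_*\mathsf y$ and $Y^\perp=\sqrt{E_*}A^{-1/2}\mathsf z$. By \eqref{eq:eps}, $y_*\leq\la$ and $\beta E_*\geq\la^{-2}$. In these variables the linear term in $\mathsf z$ has a coefficient $O(K^C\la)$. So \eqref{eq:rem} gives, for $|Y|_*\leq3\la^{1/20}$,
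\[
|U/E_*-U_0|\leq\la^{1/20}(1+|\mathsf y|^4+\|\mathsf z\|_2^2),\qquad U_0=\mathsf y^4-\xi_L(0)\cdot\mathsf y+(\mathsf z,\mathsf z).
\]
This also holds for complex arguments. On bounded sets, $U/E_*$ is therefore within $O(\la^{1/20})$ of $U_0$ in $C^3$.

By \eqref{eq:clt}, we may assume that $|\xi_L(0)|$ is bounded away from $0$ and $\infty$, outside an event of arbitrarily small probability. Then $U_0$ has a unique minimizer, which is nondegenerate. Hence $U$ has a unique minimizer $Y_*=y_*\mathsf y_*+Y_*^\perp$, and
\[
4\mathsf y_*^2\,\mathsf y_*=\xi_L(0)+o(1).
\]
The Euler--Lagrange equation in $Y^\perp$ and \eqref{eq:rem} give
\[
Y_*^\perp=\tfrac\eps2A^{-1}f^\perp+O(K^C\eps\la^{1/20}).
\]

We now apply Laplace's method. The large parameter is $\beta E_*\geq\la^{-2}$ and the dimension is at most $K^C$. So both the cubic Taylor remainder and the error $O(\la^{1/20})$ in the Hessian tend to zero after multiplication by any power of the dimension that occurs. The law of $(\mathsf y,\mathsf z)$ is thus within $o(1)$, in total variation, of the Gaussian law centered at the minimizer, with inverse covariance $\beta E_*\nabla^2U_0$. In particular, $Y^\perp-Y_*^\perp$ is asymptotically Gaussian with covariance $(2\beta A)^{-1}$.

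Finally we undo the scaling. We have $A(2\pi p/T)\sim4\pi^2T^{-2}\,p\cdot\Sigma_*p$, and
\[
\Big(\frac{y_*}s\Big)^3=\frac{L^{-d/2}}{\sg g},\qquad\frac{\eps T^{2-d/2}}s=L^{2-d/2},\qquad\frac{T^{2-d}}{\beta s^2}=L^{2-d}.
\]
With \eqref{eq:transfer} and \eqref{eq:clt}, this proves both theorems with $b_*=4g\sg_*$ and with $2p\cdot\Sigma_*p$ in place of $a_*|p|^2$. The law of $\varphi$ is invariant under the symmetries of the cube, hence so is $p\cdot\Sigma_*p$. Therefore $2\Sigma_*$ is a multiple $a_*$ of the identity, and the proof is complete.

\section{Discussion: the role of the dimension}\label{s:disc}

The combination $\la\eps^2=g\ell^{6-d}$ does not depend on how we normalize the block spin. It measures the nonlinearity felt by a field of the size that the disorder produces. Its decay allows $\la$ and $\eps/\la$ to tend to zero together, which is the content of \eqref{eq:eps}. Temperature plays a smaller role, since $\beta\eps^2=\ell^2$.

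Power decay is also what makes the rare regions tractable. A region that is bad at one level costs at most a power of $1/\la$ in the free energy. A bounded number of steps later, this cost is small compared with the stiffness, and such regions are still sparse. In $d=6$ the coupling is expected to decay only logarithmically, and this argument does not apply.

Our results concern convergence in law at $\nu_c$. We have not proved pointwise asymptotics for the correlation functions, uniqueness of $\nu_c$, or the exponents that describe the approach $\nu\to\nu_c$.

\appendix

\section{Estimates for the convex problem}

We use the notation of Section~\ref{s:step}. The first lemma combines the Combes--Thomas estimate \cite{CT} with the coupling of Langevin dynamics from \cite{FS}.

\begin{lem}\label{l:decay}
Consider the minimizer of $\cU^t$, or its Gibbs measure at inverse temperature $\beta$, in some of the variables $Y_y$, with the others held fixed. Suppose that two choices of the data agree within distance $D/10$ of $x$. Then the minimizers differ negligibly at $x$. The Gibbs measures can be coupled so that the same holds almost surely.

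Moreover, \eqref{eq:phit} holds, and $M^{-1}$ and $e^{-tM}$ have norm at most $K^C$ on $\ell^\infty$.
\end{lem}

\begin{proof}
Let $\mathsf d(y)=|y-x|$, $\varrho=c\sqrt\kappa/(KW)$ and $\mathsf w=e^{-\varrho\mathsf d}$. An average $\mathsf H$ of Hessians of $\cU^t$ is the sum of two symmetric matrices. One has norm $O(1)$ and range $O(W)$. The other has norm $O(K^{-2})$ and range $O(K)$.

Let $\mathsf H_i$ be one of them, with range $\mathsf r$. The function $z\mapsto e^{z\mathsf d}\mathsf H_ie^{-z\mathsf d}$ is entire of exponential type at most $\mathsf r$, and has constant norm on the imaginary axis. By the Phragm\'en--Lindel\"of principle, its norm is at most $\|\mathsf H_i\|e^{\mathsf r|\mathrm{Re}\,z|}$. Its first derivative at $0$ is antisymmetric. By the Cauchy estimate, the remaining Taylor terms at $z=-\varrho$ are $O(\|\mathsf H_i\|\mathsf r^2\varrho^2)=O(W^2\varrho^2)$. With \eqref{eq:convex} and $c$ small, this gives
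\begin{equation}\label{eq:CT}
(\mathsf w^2\zeta,\mathsf H\zeta)\gtrsim\kappa K^{-2}\|\mathsf w\zeta\|_2^2 .
\end{equation}

Take two reflected Langevin diffusions driven by the same noise, whose drifts differ by a vector field $\mathsf F$. The constraint is a product of balls, so the reflection at each site can only decrease the weighted distance. By \eqref{eq:CT},
\begin{equation}\label{eq:wt2}
\limsup_{t\to\infty}\|\mathsf w(Y_t-\tilde Y_t)\|_2\les K^2\kappa^{-1}\sup\|\mathsf w\mathsf F\|_2 .
\end{equation}
This yields a coupling of the Gibbs measures. Without noise, it yields the same bound for the minimizers.

To compare two choices of the data, condition on the variables at distance more than $D/10$ from $x$. Then $\|\mathsf F\|\leq\la^{-C}$, and $\mathsf F$ vanishes within distance $D/20$ of $x$. Since $\varrho D\gtrsim P^2$, the right side of \eqref{eq:wt2} is negligible.

For \eqref{eq:phit}, use $\|\mathsf F\|\leq K^C\la$ and $\|\mathsf w\|_2\leq K^C$. The bounds on $M^{-1}$ and $e^{-tM}$ follow in the same way from \eqref{eq:CT}, because $2M$ is the Hessian of $\cU^0$ at $0$.
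\end{proof}

\begin{lem}\label{l:lin}
The estimate \eqref{eq:L} holds.
\end{lem}

\begin{proof}
By linearity, consider the scalar field $Y'=\theta1_B$. Let $u=\cL Y'$ and $\mathsf r=1_B-Qu$. Comparison with the zero field gives
\[
(u,Au)+K^{d-2}\|\mathsf r\|_2^2\leq K^{d-2}.
\]
Since $A\gtrsim-\kappa\Delta$, \eqref{eq:poin} yields $\|u\|_2\les K^{d/2}/\sqrt\kappa$.

The Euler--Lagrange equation is $Au=K^{d-2}Q^*\mathsf r$. The field $K^dQ^*\mathsf r$ is a blockwise constant field convolved $n-1$ times with $\rho$. Each convolution absorbs one discrete derivative at a cost $2/K$. Taking $n>d$, we obtain
\[
\|\nabla^{j+2}u\|_2\les\kappa^{-1}K^{d/2-j-2},\qquad0\leq j\leq d.
\]
The Sobolev inequality on cubes of side $K$ now gives $\|u\|+K\|\nabla u\|\les1/\kappa$.

By \eqref{eq:CT}, we also have $|u_x|\leq K^Ce^{-\varrho|x-KB|}$. Use the first bound for the $O((WP^2)^d)$ blocks $B$ nearest to $x$, and the second for the others. Summing over $B$ proves the lemma.
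\end{proof}

\section{Multiplicative families}

\begin{lem}\label{l:poly}
Let $(G_S)$ be a complex multiplicative family on tiles, with $|G^\sharp(X)|\leq\prod_{t\in X}w_t$. Put $E(S)=\sum_{t\in S}\log(1+2w_t)$.
\begin{enumerate}
\item[(a)] Let $\cB\subset\cN\subset Z$, where $\cN$ contains all tiles of $Z$ within $\mathsf r$ tiles of $\cB$. Then
\[
|G_ZG_{\cN\setminus\cB}-G_{Z\setminus\cB}G_\cN|\leq2^{1-\mathsf r}e^{2E(Z)}.
\]
\item[(b)] Group the tiles into cells of side $\mathsf r$ tiles, and declare some cells open. Assume that $E(Z)\leq E_0$ and $G_Z\geq e^{-E_0}$ for every clique $Z$ of open cells, where $E_0\geq1$. For a set $S$ of cells, let
\[
G^*_S=G_S\exp\Big(-\sum_{Z\subset S}(\log G)^\sharp(Z)\Big),
\]
where the sum is over cliques of open cells and the transform is taken over cells. Call a cell deep if all cells touching it are open. Then
\[
|(G^*)^\sharp(X)|\leq\prod_{B\in X}e^{O(E_0)+E(\{B\})}\,2^{-c\mathsf r1\{B\text{ deep}\}}.
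\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $G_S(z)=\sum_{X\subset S}G^\sharp(X)z^{|X|}$. This is again a multiplicative family, and $|G_S(z)|\leq e^{E(S)}$ for $|z|\leq2$. Near $z=0$, write
\[
\log G_S(z)=\sum_{X\subset S}c_X(z).
\]
By multiplicativity, $c_X=0$ unless $X$ is connected. Also $c_X(z)=O(z^{|X|})$. Indeed, if each tile is given its own variable, then $c_X$ vanishes as soon as one variable in $X$ does.

(a) The logarithm of $G_ZG_{\cN\setminus\cB}/(G_{Z\setminus\cB}G_\cN)$ is the sum of $c_X$ over the connected $X\subset Z$ that meet both $\cB$ and $Z\setminus\cN$. It is therefore $O(z^{\mathsf r})$. So the polynomial $G_ZG_{\cN\setminus\cB}-G_{Z\setminus\cB}G_\cN$ vanishes to order $\mathsf r$ at $0$. Apply the Schwarz lemma on $|z|\leq2$ and evaluate at $z=1$.

(b) The function $\log G_S^*(z)$ is the sum of $c_{X'}$ over the connected sets $X'$ of tiles in $S$ for which the cells met by $X'$ do not form a clique of open cells. Hence $(G^*)^\sharp(X)$ is a sum of products $\prod_i(e^{c_{X_i}}-1)$, over collections of such sets that together meet exactly the cells of $X$.

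If $X_i$ meets a deep cell, it must meet two non-touching cells. Then $|X_i|\geq\mathsf r$, and, being connected, $X_i$ meets $O(|X_i|/\mathsf r)$ cells. So $(G^*)^\sharp(X)$ vanishes at $z=0$ to order at least $c\mathsf r$ times the number of deep cells in $X$.

Multiply it by the product of $G_{Z'}(z)$ over all pairs $Z'\subset Z$, with $Z$ a clique of open cells in $X$. This clears the denominators. The result is a polynomial that vanishes to the same order and is bounded by $e^{E(X)+O(E_0)|X|}$ on $|z|=2$. At $z=1$ the multiplier is at least $e^{-O(E_0)|X|}$. The Schwarz lemma gives the claim.
\end{proof}

\end{document}
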